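\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\vB}{\mathbf{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ket}[1]{\lvert#1\rangle}
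\newcommand{\bra}[1]{\langle#1\rvert}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\Ex}{\mathbb{E}}

\title{Explicit lossless quantum expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of degree $d$ is a lossless expander if every small set has almost $d$ neighbors per vertex. Eigenvalue bounds cannot certify this. We study the quantum analogue: a tuple of $d$ matrices which sends every small subspace to $d$ almost orthogonal copies of itself. This is stronger than lossless dimension expansion, and it lies beyond the spectral barrier for quantum expanders.

We construct such tuples explicitly. For every $\varepsilon>0$, we give $\mathrm{poly}(1/\varepsilon)$ unitaries on $\bC^N$ which are $\varepsilon$-lossless on all subspaces of dimension at most $\mathrm{poly}(\varepsilon)N$. For every imbalance $T$, we give rectangular tuples whose degree and subspace dimension are both optimal up to a factor $T^{o(1)}$ that does not depend on $N$.

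The main ingredient is a derandomized decoupling theorem. We decouple $m$ qubits from an arbitrary reference system, with nearly optimal entropy loss, using $\mathrm{polylog}(m)$ random bits regardless of the size of the input. As an application, we obtain explicit measurements for the stable recovery of $N\times N$ matrices of rank $r$, whose number is $Nr\cdot(N/r)^{o(1)}$.
\end{abstract}

\section{Introduction}

\subsection{Lossless expansion in graphs and in linear algebra}

In a graph of degree $d$, a set $W$ has at most $d|W|$ neighbors. The graph is a \emph{lossless expander} if every small set has at least $(1-\varepsilon)d|W|$ of them. Many applications of expanders, including linear-time decoding and sparse recovery, rely on this property; see \cite{HLW06,BGIKS08}. Random graphs have it, but the spectral gap does not detect it: Kahale \cite{Kah95} showed that a nearly optimal gap is compatible with expansion by only about $d/2$. The first explicit constant-degree lossless expanders are due to Capalbo, Reingold, Vadhan, and Wigderson \cite{CRVW02}. Later constructions include highly unbalanced ones \cite{GUV09}, simpler ones \cite{Gol24,CRT23}, and two-sided ones \cite{HLMRZ25}.

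In linear algebra, graphs are replaced by tuples of matrices and sets by subspaces. Li, Qiao, Wigderson, Wigderson, and Zhang \cite{LQWWZ} showed that the theory then splits in two. \emph{Dimension expansion} only counts the dimensions spanned by the images of a subspace. \emph{Quantum expansion} \cite{Has07,BT07} is a spectral condition, and it also controls angles. The second implies the first \cite{LZ08}, but not conversely: a dimension expander can consist of matrices arbitrarily close to the identity \cite{LQWWZ}.

On the dimension side, Guruswami, Resch, and Xing \cite{GRX21} constructed lossless expanders over large finite fields. Their method is algebraic and gives no information about angles. On the quantum side, the explicit constructions we know of \cite{Har08,BST10,JMRW22,IJJS26,Jai26} are analyzed through the spectral gap, and they meet the same barrier as graphs. Indeed, the second singular value of $d$ unitaries is at least $2\sqrt{d-1}/d-o(1)$ \cite{Has07}, and at that value the usual argument certifies expansion by only about $d/4$.

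In this paper, we construct tuples which are lossless in the quantum sense: the images of a small subspace are almost \emph{orthogonal}. Our route is through \emph{decoupling}, the quantum form of randomness extraction. The standard decoupling theorem applies a random unitary from a $2$-design \cite{DBWR14,SDTR13}, and such spectral constructions need long seeds \cite{BFSS14}. We show that exponentially fewer random bits suffice. Once the seed is shorter than the output, lossless expansion follows.

\subsection{Definitions}

\subsubsection{Lossless quantum expanders}

We call $\vB=(B_1,\dots,B_d)\in\M(M\times N,\bC)^d$ a \emph{stochastic tuple} if $\sum_iB_i^*B_i=dI_N$. Every tuple of unitaries is stochastic. The associated quantum operator is
\[
\Phi_\vB(X)=\frac1d\sum_{i=1}^dB_iXB_i^*.
\]
For a unitary tuple, we write $\sigma(\vB)$ for the norm of $\Phi_\vB$ on traceless matrices, with respect to the Schatten-$2$ norm. Quantum expanders are tuples with $\sigma(\vB)$ bounded away from $1$.

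A \emph{state} is a positive semidefinite matrix of trace $1$, and $\dist(\rho,\rho')=\frac12\norm{\rho-\rho'}_{S_1}$ is the trace distance. The \emph{Gram matrix} of $\vB$ at a state $\rho$ is the $d\times d$ block matrix
\[
\Gamma_\vB(\rho)=\frac1d\Big[\sqrt\rho\,B_i^*B_j\sqrt\rho\,\Big]_{i,j\in[d]}.
\]
If $G=d^{-1/2}[B_1\sqrt\rho\ \cdots\ B_d\sqrt\rho]$, then $\Gamma_\vB(\rho)=G^*G$ and $\Phi_\vB(\rho)=GG^*$. So $\Gamma_\vB(\rho)$ is a state with the same non-zero eigenvalues as $\Phi_\vB(\rho)$.

\begin{definition}\label{def:lossless}
A stochastic tuple $\vB$ is an \emph{$(r,\varepsilon)$-lossless quantum expander} if
\[
\dist\Big(\Gamma_\vB(\rho),\ \tfrac1dI_d\otimes\rho\Big)\le\varepsilon
\]
for every state $\rho$ of rank at most $r$.
\end{definition}

Suppose that $\rho=P_V/\dim V$, where $P_V$ is the orthogonal projection onto a subspace $V$, and let $v_1,v_2,\dots$ be an orthonormal basis of $V$. The definition then says that the vectors $B_iv_a$ form an almost orthonormal system, in normalized trace norm. If the $B_i$ are permutation matrices and $V$ is spanned by the coordinates in a set $W$, the distance above equals $1-|\bigcup_iB_i(W)|/(d|W|)$. In that case we recover lossless expansion of graphs exactly.

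\subsubsection{Decouplers}

Let $\sA$ be a register of $n$ qubits, and let $\sR$ be any finite-dimensional register, called the \emph{reference}. Subscripts denote marginals, and $\pi_\sE$ denotes the maximally mixed state on a register $\sE$.

\begin{definition}
A state $\rho$ on $\sR\otimes\sA$ is a \emph{$\Delta$-source} if $\rho\preceq2^{n-\Delta}\,\tau\otimes I_\sA$ for some state $\tau$ on $\sR$.
\end{definition}

Equivalently, the conditional min-entropy $H_{\min}(\sA|\sR)$ is at least $\Delta-n$. Thus $\Delta$ is the amount by which it exceeds its smallest possible value $-n$, and always $\Delta\le2n$. The basic example is a purification of a state on $\sA$ of rank at most $2^{n-\Delta}$. To see that this is a $\Delta$-source, take $\tau$ to be uniform on the support of $\rho_\sR$.

\begin{definition}
Let $\sE$ consist of $m$ of the qubits of $\sA$. A family of unitaries $(U_\kappa)_{\kappa\in\{0,1\}^s}$ on $\sA$ is a \emph{$(\Delta,\varepsilon)$-decoupler} with \emph{output} $\sE$ and \emph{seed length} $s$ if, for every $\sR$ and every $\Delta$-source $\rho$,
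\[
\Ex_\kappa\ \dist\big((U_\kappa\rho U_\kappa^*)_{\sR\sE},\ \rho_\sR\otimes\pi_\sE\big)\le\varepsilon .
\]
\end{definition}

\subsection{Main results}

Throughout, $C$ denotes a sufficiently large absolute constant and logarithms are in base $2$. All of our matrices are explicit in a strong sense, described in \cref{rem:explicit}. Our first result is a quantum analogue of the theorem of \cite{CRVW02}.

\begin{theorem}\label{thm:unitary}
For every $\varepsilon\in(0,\frac12]$ and every $N=2^n\ge\varepsilon^{-C}$, there is an explicit unitary tuple $\vB\in\U(N)^d$ with $d\le\varepsilon^{-C}$ which is an $(\varepsilon^CN,\varepsilon)$-lossless quantum expander. Moreover, $\sigma(\vB)\le\varepsilon$.
\end{theorem}

Our second result concerns tuples which also compress the ambient space, by an arbitrary factor.

\begin{theorem}\label{thm:unbalanced}
Let $\varepsilon\in(0,\frac12]$, let $T\geq 1$ be a power of $2$, and put
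\[
Q=Q(T,\varepsilon)=(1/\varepsilon)^{C(\log\log(4T/\varepsilon))^3}.
\]
For every $N=2^n\ge T^2Q$, there is an explicit stochastic tuple of $d\le TQ$ matrices of size $\frac NT\times N$ which is an $\big(\frac N{T^2Q},\varepsilon\big)$-lossless quantum expander.
\end{theorem}

For fixed $\varepsilon$ we have $Q=T^{o(1)}$, independently of $N$. The following consequences of \cref{def:lossless} explain its name, and will show that \cref{thm:unbalanced} is nearly optimal.

\begin{corollary}\label{cor:dimension}
Let $\vB$ be an $(r,\varepsilon)$-lossless quantum expander with $0<\varepsilon\le\frac12$, such as those above.
\begin{enumerate}[label=\rm(\arabic*)]
\item Every subspace $V$ of dimension at most $r$ satisfies $\dim(B_1V+\dots+B_dV)\ge(1-\varepsilon)d\dim V$.
\item Every state $\rho$ of rank at most $r$ satisfies $S(\Phi_\vB(\rho))\ge S(\rho)+\log d-O(\varepsilon\log(d/\varepsilon))$, where $S$ is the von Neumann entropy.
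\end{enumerate}
\end{corollary}

\begin{proof}
For a state $\omega$, the sum of its $k$ largest eigenvalues is the maximum of $\Tr(\Pi\omega)$ over projections $\Pi$ of rank $k$. So this sum changes by at most $\varepsilon$ between states at distance $\varepsilon$. Taking $\rho=P_V/\dim V$, we find that
\begin{equation}\label{eq:top-k}
\Tr\big(\Pi\,\Phi_\vB(P_V)\big)\le\frac{\operatorname{rank}\Pi}{d}+\varepsilon\dim V\qquad\text{for every projection }\Pi.
\end{equation}
Part (1) follows by letting $\Pi$ project onto $B_1V+\dots+B_dV$. For (2), the marginal of $\Gamma_\vB(\rho)$ on the second factor is $\rho$, so $S(\Phi_\vB(\rho))-S(\rho)$ is a conditional entropy of $\Gamma_\vB(\rho)$. Conditional entropy of a $d$-dimensional register changes by $O(\varepsilon\log(d/\varepsilon))$ between states at distance $\varepsilon$ \cite{Win16}, and it equals $\log d$ for $\frac1dI_d\otimes\rho$.
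\end{proof}

A stochastic tuple of $\frac NT\times N$ matrices has $d\ge T$, because $\sum_iB_i^*B_i$ is invertible. For an integer $r$, part (1) then forces $r\le2N/T^2$. Hence both parameters of \cref{thm:unbalanced} are within a factor $2Q$ of the best possible.

Both theorems come from the following one, which is our main technical result.

\begin{theorem}\label{thm:decoupling}
Let $m\ge1$ and $\varepsilon\in(0,\frac12]$, and put $L=\log(\log(2m)/\varepsilon)$. Whenever
\[
2m+CL\le\Delta\le2n,
\]
there is an explicit $(\Delta,\varepsilon)$-decoupler on $n$ qubits with $m$ output qubits and seed length at most $CL\log^2(2m)$.
\end{theorem}

In other words, we decouple $\frac12(n+H_{\min}(\sA|\sR))-O(L)$ qubits. A Haar-random unitary achieves the same with $\log(1/\varepsilon)$ in place of $O(L)$ \cite{DBWR14}, and the main term cannot be improved. The point is the seed length, which is polylogarithmic in $m$ and independent of $n$.

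Let us compare this with earlier work. Berta, Fawzi, Scholz, and Szehr \cite{BFSS14} showed that spectral constructions decouple but need long seeds. They also obtained seed length $O(\log(1/\varepsilon))$ by a probabilistic argument, for sources with no reference system. Extraction of classical bits from quantum sources was studied by Berta, Fawzi, and Wehner \cite{BFW14}. For pure inputs with no reference, Fawzi, Hayden, and Sen \cite{FHS13}, building on Indyk \cite{Ind07}, gave explicit uncertainty relations with seed length $\mathrm{polylog}(n)$, by combining mutually unbiased bases with classical extractors. Haar-random isometries with the property in \cref{def:lossless} appear as ``forgetful'' channels in work of Hayden and Penington \cite{HP20}. We are not aware of an earlier explicit construction with the guarantees of any of our three theorems.

Our proof keeps the two-stage outline of \cite{Ind07,FHS13}: first expose some entropy by a measurement, then hash it. The new step is \cref{lem:hashing}. It uses a quantum expander controlled by a small register, in the spirit of the zig-zag product \cite{CRVW02,BST10}, to expose entropy using $O(\log(1/\varepsilon))$ random bits in the presence of a reference. Bounding a sum of tests by their pairwise overlaps is familiar from monogamy games \cite{TFKW13}. The remaining ingredients are standard: universal hashing, block-source extraction \cite{NZ96,SZ99}, and the quantum one-time pad \cite{AMTW00}.

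\subsection{Connections with low-rank matrix recovery}

Lossless expanders give explicit measurements for stable sparse recovery in the $\ell_1$ norm \cite{BGIKS08}. The matrix version of this problem asks for a linear map from which every matrix of rank about $r$ can be recovered, even with noise. Random maps do this with $O(Nr)$ measurements \cite{RFP10,CP11}, which is optimal. Forbes and Shpilka \cite{FS12} gave explicit maps with $O(Nr)$ measurements, but for exact recovery without noise. We obtain explicit maps which are stable, with absolute constants.

\begin{theorem}\label{thm:recovery}
For every $N=2^n$ and $1\le r\le N$, there is an explicit quantum operator $\Phi:\M(N,\bC)\to\M(M,\bC)$ with
\[
M^2\le Nr\cdot2^{O((\log\log(4N/r))^3)}
\]
and the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item Every Hermitian $X$ of rank at most $r$ satisfies $0.7\norm X_{S_1}\le\norm{\Phi(X)}_{S_1}\le\norm X_{S_1}$.
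\item Let $X$ be any Hermitian matrix and suppose $\norm{\Phi(X)-Y}_{S_1}\le\eta$. Let $\widehat X$ minimize $\norm{\widehat X}_{S_1}$ among Hermitian matrices with $\norm{\Phi(\widehat X)-Y}_{S_1}\le\eta$. Then
\[
\norm{\widehat X-X}_{S_1}\le4\sum_{i>r}s_i(X)+16\eta,
\]
where $s_1(X)\ge s_2(X)\ge\cdots$ are the singular values of $X$.
\end{enumerate}
\end{theorem}

The Hermitian matrix $\Phi(X)$ consists of $M^2$ real measurements of $X$. Part (1) is a deterministic counterpart of the trace-norm dimension reduction of Harrow, Montanaro, and Short \cite{HMS15}, and it holds for all low-rank matrices at once.

\subsection{Notation and basic definitions}\label{sec:prel}

We write $\norm\cdot_{S_p}$ for the Schatten-$p$ norm, and $\norm\cdot$ for the Euclidean norm of a vector or the operator norm of a matrix. For a vector $\psi$, not necessarily of norm $1$, we write $\psi_\sB$ for the marginal of $\proj\psi$ on $\sB$. The marginals of a vector on complementary registers have the same non-zero eigenvalues. We omit identity factors when an operator acts on only some of the registers. We write $\pi_\ell$ for the uniform state on $\ell$ bits.

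The \emph{fidelity} of positive semidefinite matrices is $F(\alpha,\beta)=\norm{\sqrt\alpha\sqrt\beta}_{S_1}$. We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item $\norm{G^*G'}_{S_1}=F(GG^*,G'G'^*)$. In particular, $|\langle\xi,\xi'\rangle|\le F(\xi_\sB,\xi'_\sB)$ for vectors $\xi,\xi'$ in $\sR\otimes\sB$.
\item If $\alpha\preceq c\alpha'$ and $\beta\preceq c\beta'$, then $F(\alpha,\beta)\le cF(\alpha',\beta')$.
\item If $\alpha,\beta$ are states, then $F(\alpha,\beta)^2\le\Tr(\sqrt\alpha\sqrt\beta)$.
\end{enumerate}
The first follows from polar decomposition. The second holds because $\sqrt\alpha$ is a contraction times $\sqrt{c\alpha'}$. The third is H\"older's inequality for $\alpha^{1/4}\cdot\alpha^{1/4}\beta^{1/4}\cdot\beta^{1/4}$.

Two properties of sources are immediate from the definition. A unitary on $\sA$ sends $\Delta$-sources to $\Delta$-sources. Also, since $I_\sD=2^j\pi_\sD$ for a register $\sD$ of $j$ qubits,
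\begin{equation}\label{eq:move}
\text{moving $j$ qubits from $\sA$ to $\sR$ turns a $\Delta$-source into a $(\Delta-2j)$-source.}
\end{equation}
This move preserves the condition $\Delta\le2n$, which guarantees that all registers we split off exist.

Finally, we need one family of ordinary quantum expanders. For every $N\ge2$, consider the images of the six unit quaternions $(1\pm2\mathbf i)/\sqrt5$, $(1\pm2\mathbf j)/\sqrt5$, $(1\pm2\mathbf k)/\sqrt5$ in the $N$-dimensional irreducible representation of $\mathrm{SU}(2)$. By the theorem of Lubotzky, Phillips, and Sarnak \cite{LPS86}, this tuple has $\sigma\le2\sqrt5/6$; see \cite[Appendix C]{IJJS26}. Adding two copies of the identity gives eight unitaries with $\sigma\le0.81$. For $t\ge3$, take all products of length $\lfloor t/3\rfloor$, and repeat them to get $q=2^t$ unitaries $(V_u)_{u\in\F_q}$. Then the map $\Theta(X)=\Ex_uV_u^*XV_u$ satisfies
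\begin{equation}\label{eq:expander}
\norm{\Theta(X)}_{S_2}\le2^{-t/20}\norm X_{S_2}\qquad\text{whenever }\Tr X=0.
\end{equation}

\subsection{Organization}

\cref{sec:decoupling} contains the proof of \cref{thm:decoupling}. In \cref{sec:lossless}, we turn decouplers into lossless quantum expanders and prove \cref{thm:unbalanced,thm:unitary}. The application to matrix recovery is proved in \cref{sec:recovery}. \cref{sec:conclusion} lists some open problems.

\section{Decouplers with short seeds}\label{sec:decoupling}

The main work is to decouple a constant fraction of the available qubits.

\begin{proposition}\label{prop:round}
There is an absolute constant $C_0\ge2$ such that the following holds. Let $m,L\ge1$ be integers, and put $J=\log(2+m/L)$. If $C_0(m+L)\le\Delta\le2n$, then there is an explicit $(\Delta,\,C_0J2^{-L})$-decoupler on $n$ qubits with $m$ output qubits and seed length at most $C_0JL$.
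\end{proposition}

We first deduce \cref{thm:decoupling} by applying this repeatedly.

\begin{proof}[Proof of \cref{thm:decoupling}]
Let $L'=\lceil\log(C_1\log^2(2m)/\varepsilon)\rceil$ for a large absolute constant $C_1$. Then $L'=O(L)$, so we may assume that $\Delta\ge2m+2C_0L'$.

We work in rounds, with an independent seed for each, and move the output of each round to the reference. Suppose that $m'\ge1$ qubits remain to be decoupled. By \eqref{eq:move}, for every choice of the earlier seeds, the current state is a $\Delta'$-source with
\[
\Delta'=\Delta-2(m-m')\ge2m'+2C_0L'\ge C_0\big(\lceil m'/C_0\rceil+L'\big).
\]
So \cref{prop:round} decouples $\lceil m'/C_0\rceil$ further qubits from $\sR$ and from all earlier outputs.

After $O(\log(2m))$ rounds we have $m'=0$. By the triangle inequality, the errors of the rounds add. In each round $J=O(\log(2m))$, so the total error is $O(\log^2(2m))2^{-L'}$, which is at most $\varepsilon$ if $C_1$ is large. The total seed length is $O(L'\log^2(2m))$.
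\end{proof}

We now turn to \cref{prop:round}. Fix $q=2^t$, and split the input as $\sA=\sD\otimes\sB$, where $\sD$ has $2t$ qubits. Index the standard basis of $\sD$ by pairs $w=(a,b)\in\F_q^2$. For $k\in\F_q$, define
\begin{equation}\label{eq:W}
W_k=\sum_{a,b\in\F_q}\proj{a,b}\otimes V_{a+kb},
\end{equation}
where the $V_u$ act on $\sB$ and satisfy \eqref{eq:expander}. We will apply $W_k$ and then measure $\sD$ in the Hadamard basis.

Here is the idea. If the reference can predict this measurement, then the conjugate variable $w$ must be nearly independent of $\sB$. If this happened for two different values of $k$, then the state of $\sB$ would be nearly invariant under the expander. But the state of $\sB$ in a source is concentrated on a small part of its space, so it is far from invariant. Thus the ways of predicting the outcome for different $k$ are almost orthogonal, and a number of values of $k$ that does not depend on $t$ is enough.

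The first lemma says in what sense a source is concentrated. It is a form of the duality between min- and max-entropy \cite{KRS09}, and we include the short proof.

\begin{lemma}\label{lem:concentrated}
Let $\psi\in\sR\otimes\sB\otimes\sP$ be a unit vector such that $\psi_{\sR\sB}$ is a $\Delta$-source with input $\sB$. Then $\omega=\psi_{\sB\sP}$ satisfies
\[
\norm{\Tr_\sB\sqrt\omega}_{S_2}^2\le2^{-\Delta}\dim\sB .
\]
\end{lemma}

\begin{proof}
Let $c=2^{-\Delta}\dim\sB$, so that $\psi_{\sR\sB}\preceq c\,\tau\otimes I_\sB$. Put $v=\omega^{-1/2}\psi$ and $\chi=(c\tau)^{-1/2}\psi$, with inverses taken on the supports. Then $v_{\sB\sP}$ is a projection, so $v_\sR\preceq I$. Similarly $\chi_{\sR\sB}\preceq I$, so $\chi_\sP\preceq I$. For every operator $Z$ on $\sP$, we have
\[
\big|\Tr(Z\Tr_\sB\sqrt\omega)\big|=|\langle v,Z\psi\rangle|=\sqrt c\,\big|\langle\sqrt\tau\,v,\,Z\chi\rangle\big|\le\sqrt{c\,\Tr(\tau v_\sR)\Tr(Z^*Z\chi_\sP)}\le\sqrt c\,\norm Z_{S_2}.\qedhere
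\]
\end{proof}

The second lemma is the only consequence of \eqref{eq:expander} that the decoupler needs.

\begin{lemma}\label{lem:overlap}
Let $\omega,\omega'$ be states on $\sB\otimes\sP$ such that $\norm{\Tr_\sB\sqrt\omega}_{S_2}^2$ and $\norm{\Tr_\sB\sqrt{\omega'}}_{S_2}^2$ are at most $2^{-t}\dim\sB$. If $k\ne k'$, then
\[
\Ex_{a,b}\ F\big(V_{a+kb}^*\,\omega\,V_{a+kb},\ V_{a+k'b}^*\,\omega'\,V_{a+k'b}\big)\le\sqrt2\cdot2^{-t/20}.
\]
\end{lemma}

\begin{proof}
The elements $a+kb$ and $a+k'b$ are independent and uniform. By (F3) and Jensen's inequality, the square of the left-hand side is at most
\[
\Tr\Big((\Theta\otimes\id)(\sqrt\omega)\cdot(\Theta\otimes\id)(\sqrt{\omega'})\Big).
\]
Write $\sqrt\omega=\pi_\sB\otimes\Tr_\sB\sqrt\omega+Y$, where $\Tr_\sB Y=0$. The two terms are orthogonal, and remain so under $\Theta\otimes\id$. The first is fixed by this map and has squared norm at most $2^{-t}$. The second has norm at most $1$ and is contracted by $2^{-t/20}$. Hence $\norm{(\Theta\otimes\id)(\sqrt\omega)}_{S_2}^2\le2\cdot2^{-t/10}$. The same holds for $\omega'$, and the Cauchy--Schwarz inequality completes the proof.
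\end{proof}

For $x\in\{0,1\}^{2t}$, let $\ket{\hat x}=2^{-t}\sum_w(-1)^{w\cdot x}\ket w$ be the Hadamard basis of $\sD$. Let $\ell=\lfloor t/40\rfloor$. For $x,y\in\{0,1\}^{2t}$, let $h_y(x)$ be the first $\ell$ bits of the product $xy$ in the field with $2^{2t}$ elements. For $x\ne x'$, we have
\begin{equation}\label{eq:universal}
\Pr_y\big[h_y(x)=h_y(x')\big]=2^{-\ell}.
\end{equation}
The next lemma is the heart of the paper.

\begin{lemma}\label{lem:hashing}
Let $L\geq 1$ and $t\ge140L$, and let $\mathcal K\subseteq\F_q$ have size $2^{2L+1}$. Let $\rho$ be a $5t$-source on $\sR\otimes\sA$, and define operators on $\sR$ by $\rho^k_x=\Tr_\sB\bra{\hat x}W_k\rho W_k^*\ket{\hat x}$. Then
\[
\Ex_{k\in\mathcal K}\ \Ex_y\ \dist\Big(\sum_x\proj{h_y(x)}\otimes\rho_x^k,\ \ \pi_\ell\otimes\rho_\sR\Big)\le2^{-L}.
\]
\end{lemma}

\begin{proof}
Let $e_k$ be the average over $y$ of the distance in the statement. We will write $e_k=\langle\psi,\varphi^k\rangle$, where $\psi$ is a fixed unit vector and the $\varphi^k$ are almost orthogonal.

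Both states in the distance are block diagonal. So there are operators $0\preceq\Lambda^k_{y,z}\preceq I$ on $\sR$, indexed by $z\in\{0,1\}^\ell$, such that
\[
e_k=\sum_x\Tr(H^k_x\rho^k_x),\qquad\text{where}\qquad H^k_x=\Ex_y\Big(\Lambda^k_{y,h_y(x)}-\Ex_z\Lambda^k_{y,z}\Big).
\]
Here we used that $\sum_x\rho_x^k=\rho_\sR$. Each $H_x^k$ is Hermitian and has norm at most $1$. We also have $H^k_x=\Ex_y\sum_zf_x(y,z)\Lambda^k_{y,z}$, where $f_x(y,z)=\mathbf 1[h_y(x)=z]-2^{-\ell}$. By \eqref{eq:universal},
\[
\Ex_y\sum_zf_x(y,z)f_{x'}(y,z)=(1-2^{-\ell})\,\mathbf 1[x=x'].
\]
Bessel's inequality therefore gives $\sum_x\norm{H_x^kv}^2\le\Ex_y\sum_z\norm{\Lambda^k_{y,z}v}^2\le2^\ell\norm v^2$ for every $v\in\sR$. That is,
\begin{equation}\label{eq:bessel}
\sum_x(H_x^k)^2\preceq2^\ell I .
\end{equation}

Let $\psi\in\sR\otimes\sD\otimes\sB\otimes\sP$ be a purification of $\rho$, and write $W_k\psi=\sum_x\ket{\hat x}\otimes\psi_x^k$. Define
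\[
\xi^k=\sum_x\ket{\hat x}\otimes H_x^k\psi_x^k\qquad\text{and}\qquad\varphi^k=W_k^*\xi^k.
\]
Then $\norm{\varphi^k}\le1$ and $e_k=\langle\psi,\varphi^k\rangle$.

To compare different values of $k$, we return to the standard basis of $\sD$. We have $\xi^k=\sum_w\ket w\otimes\xi^k_w$, where
\[
\xi^k_w=2^{-t}\sum_x(-1)^{w\cdot x}H_x^k\psi_x^k.
\]
Let $\omega^k=(W_k\psi)_{\sB\sP}$. Any operator $G\succeq0$ on $\sB\otimes\sP$ commutes with the $H_x^k$. By \eqref{eq:bessel}, the row operator $(\pm H_x^k)_x$ has norm at most $2^{\ell/2}$, so
\[
\norm{\sqrt G\,\xi_w^k}^2\le2^{\ell-2t}\sum_x\norm{\sqrt G\,\psi_x^k}^2=2^{\ell-2t}\Tr(G\omega^k).
\]
As $G$ was arbitrary, we conclude that
\begin{equation}\label{eq:dominated}
(\xi_w^k)_{\sB\sP}\preceq2^{\ell-2t}\,\omega^k\qquad\text{for every }w.
\end{equation}
Note that the right-hand side does not depend on $w$.

By \eqref{eq:move}, $W_k\rho W_k^*$ is a $t$-source with input $\sB$ and reference $\sR\otimes\sD$. So \cref{lem:concentrated} shows that every $\omega^k$ satisfies the hypothesis of \cref{lem:overlap}. For $k\ne k'$, we obtain
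\begin{align}
|\langle\varphi^k,\varphi^{k'}\rangle|&\le\sum_{a,b}\big|\big\langle V_{a+kb}^*\,\xi^k_{(a,b)},\ V_{a+k'b}^*\,\xi^{k'}_{(a,b)}\big\rangle\big|\notag\\
&\le2^\ell\,\Ex_{a,b}F\big(V_{a+kb}^*\omega^kV_{a+kb},\ V_{a+k'b}^*\omega^{k'}V_{a+k'b}\big)\label{eq:step-fid}\\
&\le\sqrt2\cdot2^{-t/40}\le2^{-2L-1},\label{eq:step-exp}
\end{align}
where \eqref{eq:step-fid} uses (F1), (F2) and \eqref{eq:dominated}, and \eqref{eq:step-exp} uses \cref{lem:overlap} and the bounds $\ell\le t/40$ and $t\ge140L$. Finally,
\[
\Ex_ke_k\le\Big\lVert\Ex_k\varphi^k\Big\rVert\le\Big(\frac1{|\mathcal K|}+2^{-2L-1}\Big)^{1/2}=2^{-L}.\qedhere
\]
\end{proof}

In \cref{lem:hashing}, the index $k$ is short but the hash key $y$ is long. We remove this cost by extracting $y$ itself from $\sB$. The following definition is convenient for the induction.

\begin{definition}
A family of projective measurements $(\Pi^\kappa_z)_{z\in\{0,1\}^\ell}$ on $\sA$, indexed by $\kappa\in\{0,1\}^s$, is a \emph{$(\Delta,\varepsilon)$-extractor} with $\ell$ output bits and seed length $s$ if every $\Delta$-source $\rho$ satisfies
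\[
\Ex_\kappa\ \dist\Big(\sum_z\proj z\otimes\Tr_\sA(\Pi_z^\kappa\rho),\ \ \pi_\ell\otimes\rho_\sR\Big)\le\varepsilon.
\]
\end{definition}

\begin{lemma}\label{lem:extractor}
Let $L\ge1$ be an integer, and define $\ell_0=280L$ and $\ell_{j+1}=\ell_j+\lfloor\ell_j/80\rfloor$. For every $j\ge0$ and every $n\ge160\ell_j$, there is an explicit $(320\ell_j,\,(j+1)2^{-L})$-extractor on $n$ qubits with $\ell_j$ output bits and seed length $O((j+1)L)$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, apply \cref{lem:hashing} with $t=40\ell_0$, and let the seed be the pair $(k,y)$, which has $O(L)$ bits. The measurement applies $W_k$, reads $x$ from $\sD$ in the Hadamard basis, and reports $h_y(x)$. The hypothesis of the lemma holds because $5t\le320\ell_0$.

For the inductive step, let $t=\lfloor\ell_j/2\rfloor\ge140L$, and split $\sA=\sD\otimes\sB$ as before. Then $\ell_{j+1}-\ell_j=\lfloor t/40\rfloor\ge\ell_j/160$, so
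\begin{equation}\label{eq:budget}
320\ell_{j+1}-4t\ge320\ell_j .
\end{equation}
In particular, $\sB$ has at least $160\ell_j$ qubits. Let $(\Pi_z^\kappa)$ be the extractor on $\sB$ given by induction, and let $y(z)$ be the first $2t$ bits of $z$. The new extractor has seed $(k,\kappa)$, output $(z,z')$, and projections
\[
W_k^*\Bigg(\sum_{x:\ h_{y(z)}(x)=z'}\proj{\hat x}\otimes\Pi_z^\kappa\Bigg)W_k .
\]
Its seed is $2L+1$ bits longer than the previous one.

Let $\rho$ be a $320\ell_{j+1}$-source. By \eqref{eq:move} and \eqref{eq:budget}, for each $k$, the state $W_k\rho W_k^*$ is a $320\ell_j$-source with input $\sB$ and reference $\sR\otimes\sD$. So, on average over $\kappa$, the joint state of $z$, $\sR$ and $\sD$ is within $(j+1)2^{-L}$ of
\[
\pi_{\ell_j}\otimes(W_k\rho W_k^*)_{\sR\sD}.
\]
Measuring $\sD$, appending $z'=h_{y(z)}(x)$ and discarding $x$ cannot increase this distance. In the displayed state, $y(z)$ is a uniform key, independent of $\sR$, $\sD$ and the other bits of $z$. Since $\rho$ is a $5t$-source, \cref{lem:hashing} shows that these operations take the displayed state to within $2^{-L}$ of $\pi_{\ell_{j+1}}\otimes\rho_\sR$, on average over $k$. The triangle inequality finishes the induction.
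\end{proof}

It remains to turn classical random bits into decoupled qubits. For $z=(z',z'')\in\{0,1\}^{2m}$, let $S_z=X^{z'}Z^{z''}$ be the corresponding Pauli operator on a register $\sE$ of $m$ qubits. Recall that
\begin{equation}\label{eq:pad}
\Ex_zS_zYS_z^*=(\Tr_\sE Y)\otimes\pi_\sE
\end{equation}
for every operator $Y$ on a system containing $\sE$.

\begin{proof}[Proof of \cref{prop:round}]
Let $j$ be minimal with $\ell_j\ge2m$. Then $j+1=O(J)$ and $\ell_j\le\max\{280L,4m\}$. If $C_0$ is large, we therefore have $\Delta-2m\ge320\ell_j$.

Write $\sA=\sE\otimes\sA'$. Let $(\Pi_z^\kappa)$ be the extractor on $\sA'$ from \cref{lem:extractor}, with all but $2m$ of its output bits discarded. Define the unitaries
\[
U_\kappa=\sum_zS_z\otimes\Pi_z^\kappa .
\]
Since the projections $\Pi^\kappa_z$ are orthogonal for different $z$,
\[
(U_\kappa\rho U_\kappa^*)_{\sR\sE}=\sum_zS_z\Tr_{\sA'}(\Pi_z^\kappa\rho)S_z^* .
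\]
By \eqref{eq:move}, $\rho$ is a $(\Delta-2m)$-source with input $\sA'$ and reference $\sR\otimes\sE$. So, on average over $\kappa$, the last expression is within $(j+1)2^{-L}$ of $\Ex_zS_z\rho_{\sR\sE}S_z^*$. This equals $\rho_\sR\otimes\pi_\sE$ by \eqref{eq:pad}.
\end{proof}

\begin{remark}\label{rem:explicit}
No step of the construction involves a search for a random-like object. Each $U_\kappa$ has a circuit of size $\mathrm{poly}(n,s)$, computable from $\kappa$ in deterministic polynomial time. It consists of Hadamard gates, reversible finite field arithmetic, controlled Pauli gates, and controlled applications of the six unitaries from \cref{sec:prel}. Thus every matrix in this paper can be computed from its index to $b$ bits of precision in time $\mathrm{poly}(N,b)$. By \cite{IJJS26}, the six unitaries can also be approximated by quantum circuits of size polylogarithmic in $N$ and in the inverse error, so the same holds for our unitaries.
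\end{remark}

\section{From decouplers to lossless quantum expanders}\label{sec:lossless}

In this section, we prove \cref{thm:unbalanced,thm:unitary}. Both use the following reformulation of decoupling. Let $(U_\kappa)$ be a $(\Delta,\varepsilon)$-decoupler on $\sA=\sE\otimes\sB$ with output $\sE$. For a state $\rho$ on $\sA$, define the block matrix
\[
\Gamma_\kappa(\rho)=\Big[\sqrt\rho\,U_\kappa^*\big(\ket e\bra{e'}\otimes I_\sB\big)U_\kappa\sqrt\rho\,\Big]_{e,e'\in\{0,1\}^m}.
\]

\begin{lemma}\label{lem:gram}
If $\rho$ has rank at most $2^{n-\Delta}$, then $\Ex_\kappa\dist(\Gamma_\kappa(\rho),\pi_\sE\otimes\rho)\le\varepsilon$.
\end{lemma}

\begin{proof}
The vector $\psi=\sum_i\ket i\otimes\sqrt\rho\ket i\in\sR\otimes\sA$ purifies $\rho$, so it is a $\Delta$-source. Comparing entries, $(U_\kappa\psi)_{\sE\sR}$ is the transpose of $\Gamma_\kappa(\rho)$, and $\psi_\sR$ is the transpose of $\rho$. Transposition preserves the trace distance.
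\end{proof}

For the unbalanced construction, we discard $\sE$ and record the seed in the output. This compresses the space exactly when the seed is shorter than $\sE$.

\begin{proof}[Proof of \cref{thm:unbalanced}]
Let $u=\log(4T/\varepsilon)\ge3$. For a large absolute constant $C_2$, put
\[
s=\big\lceil C_2(\log u)^3\log(1/\varepsilon)\big\rceil\qquad\text{and}\qquad m=s+\log T .
\]
Then $\log(2m)=O(\log C_2\cdot\log u)$. The seed length bound in \cref{thm:decoupling} is therefore
\[
O\big((\log C_2)^3(\log u)^3\log(1/\varepsilon)\big),
\]
which is at most $s$ once $C_2$ is large. The term $CL$ in that theorem is then also at most $s$. Put $\Delta=2m+s=2\log T+3s$. We may assume that $Q\ge2^{3s}$, so that $\Delta\le n$. Padding the seed with unused bits, we obtain a $(\Delta,\varepsilon)$-decoupler with $m$ output qubits and seed length exactly $s$.

For $\kappa\in\{0,1\}^s$ and $e\in\{0,1\}^m$, define
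\[
B_{\kappa,e}=2^{m/2}\,\ket\kappa\otimes\big(\bra e\otimes I_\sB\big)U_\kappa .
\]
These $d=2^{s+m}=2^{2s}T\le TQ$ matrices form a stochastic tuple, and each has $2^{s+n-m}=N/T$ rows. Matrices with different seeds have orthogonal ranges, so $\Gamma_\vB(\rho)=\bigoplus_\kappa2^{-s}\Gamma_\kappa(\rho)$. By \cref{lem:gram}, the tuple is $(N/2^\Delta,\varepsilon)$-lossless, and $2^\Delta\le T^2Q$.
\end{proof}

A unitary matrix has no spare room in which to record the seed. Instead, we randomize $\sE$ by a Pauli operator and then use it as the control register in \eqref{eq:W}. By \cref{lem:overlap}, the outputs for different seeds are again almost orthogonal.

\begin{proof}[Proof of \cref{thm:unitary}]
Fix an absolute integer $\alpha$ so large that, with $J=\log(2+2\alpha)$ and $\beta=\lceil C_0J\rceil+3$, we have $40\beta\le\alpha$. Put
\[
L=\lceil\log(2C_0J/\varepsilon)\rceil,\quad t=\alpha L,\quad m=2t,\quad s=\beta L,\quad\Delta=\max\{C_0(m+L),\,5t\}.
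\]
All of these are $O(\log(1/\varepsilon))$, so we may assume that $\Delta\le n$. Note that $2L+1\le s\le t/40$. \cref{prop:round} gives a $(\Delta,\varepsilon/2)$-decoupler $(U_\kappa)$ on $\sA=\sE\otimes\sB$ with $m$ output qubits, whose seed we pad to length $s$.

Identify the seeds with distinct elements of $\F_q$, where $q=2^t$. Let $W_\kappa$ be as in \eqref{eq:W}, with $\sE$ as the control register. Our tuple consists of the unitaries
\[
B_{\kappa,z}=W_\kappa^*\,(S_z\otimes I_\sB)\,U_\kappa,\qquad\kappa\in\{0,1\}^s,\quad z\in\{0,1\}^{2m}.
\]
Their number is $d=2^{s+2m}=\varepsilon^{-O(1)}$. For a matrix $X$, let $X_\kappa=\Tr_\sE(U_\kappa XU_\kappa^*)$. By \eqref{eq:pad}, we have $\Phi_\vB=\Ex_\kappa\Phi_\kappa$, where
\begin{equation}\label{eq:phi-kappa}
\Phi_\kappa(X)=\Ex_zB_{\kappa,z}XB_{\kappa,z}^*=\Ex_{a,b}\ \proj{a,b}\otimes V_{a+\kappa b}^*X_\kappa V_{a+\kappa b}.
\end{equation}

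Let $\rho$ be a state of rank at most $N/2^\Delta$, and let $G_\kappa$ be the row of blocks $(2^{-m}B_{\kappa,z}\sqrt\rho)_z$. Then the $(\kappa,\kappa')$ block of $\Gamma_\vB(\rho)$ is $2^{-s}G_\kappa^*G_{\kappa'}$, and $G_\kappa G_\kappa^*=\Phi_\kappa(\rho)$. We treat the diagonal and off-diagonal blocks separately.

In a diagonal block, $W_\kappa$ cancels. The matrices $2^{-m/2}S_z$ and the elementary matrices $\ket f\bra e$ are two orthonormal bases of $\M(2^m,\bC)$. Changing from the first to the second conjugates $G_\kappa^*G_\kappa$ into $\pi_\sE\otimes\Gamma_\kappa(\rho)$, and it fixes $4^{-m}I\otimes\rho$. By \cref{lem:gram}, the block-diagonal part of $\Gamma_\vB(\rho)$ is within $\varepsilon/2$ of $\frac1dI_d\otimes\rho$.

For the other blocks, note that $(\Tr\sqrt{\rho_\kappa})^2\le\operatorname{rank}\rho_\kappa\le2^{n-\Delta+m}\le2^{-t}\dim\sB$. Thus \cref{lem:overlap} applies, with $\sP$ trivial. Together with (F1) and \eqref{eq:phi-kappa}, it gives
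\[
\norm{G_\kappa^*G_{\kappa'}}_{S_1}=F\big(\Phi_\kappa(\rho),\Phi_{\kappa'}(\rho)\big)\le\sqrt2\cdot2^{-t/20}\qquad\text{for }\kappa\ne\kappa'.
\]
There are fewer than $2^{2s}$ such blocks, each with weight $2^{-s}$. So they add at most $2^{s-t/20}\le2^{-s}\le\varepsilon/2$ to the distance. Hence $\vB$ is $(N/2^\Delta,\varepsilon)$-lossless.

Finally, let $X$ be traceless with $\norm X_{S_2}=1$. Then $X_\kappa$ is traceless, $\norm{X_\kappa}_{S_2}^2\le2^m$, and $\norm{\Phi_\kappa(X)}_{S_2}\le1$. For $\kappa\ne\kappa'$, pairwise independence in \eqref{eq:phi-kappa} and the bound \eqref{eq:expander} give
\[
|\langle\Phi_\kappa(X),\Phi_{\kappa'}(X)\rangle|=2^{-m}\,|\langle\Theta(X_\kappa),\Theta(X_{\kappa'})\rangle|\le2^{-t/10}.
\]
Therefore $\sigma(\vB)^2\le2^{-s}+2^{-t/10}\le2^{-2L}\le\varepsilon^2$.
\end{proof}

\section{Connections with low-rank matrix recovery}\label{sec:recovery}

We now prove \cref{thm:recovery}, following the plan used for sparse vectors in \cite{BGIKS08}. We first show that a lossless quantum expander preserves the trace norm of low-rank matrices.

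\begin{lemma}\label{lem:rip}
If $\vB$ is $(r,\varepsilon)$-lossless and $X$ is Hermitian of rank at most $r$, then
\[
\norm{\Phi_\vB(X)}_{S_1}\ge(1-3\sqrt\varepsilon)\norm X_{S_1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\rho=|X|$ is a state. Let $\Sigma=I_d\otimes\operatorname{sign}(X)$, $\Gamma=\Gamma_\vB(\rho)$, and $\Gamma_0=\frac1dI_d\otimes\rho$. With $G=d^{-1/2}[B_1\sqrt\rho\ \cdots\ B_d\sqrt\rho]$, we have $\Phi_\vB(X)=G\Sigma G^*$. Since $G^*G=\Gamma$, polar decomposition gives $\norm{\Phi_\vB(X)}_{S_1}=\norm{\sqrt\Gamma\,\Sigma\sqrt\Gamma}_{S_1}$. On the other hand, $\norm{\sqrt{\Gamma_0}\,\Sigma\sqrt{\Gamma_0}}_{S_1}=1$.

By the Powers--St\o rmer inequality, $\norm{\sqrt\Gamma-\sqrt{\Gamma_0}}_{S_2}^2\le\norm{\Gamma-\Gamma_0}_{S_1}\le2\varepsilon$. By H\"older's inequality, the two trace norms above therefore differ by at most $2\sqrt{2\varepsilon}\le3\sqrt\varepsilon$.
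\end{proof}

Next, we show that a matrix with a small image cannot be concentrated on its top singular values.

\begin{lemma}\label{lem:nsp}
If $\vB$ is $(2r,\varepsilon)$-lossless, then every Hermitian $Z$ satisfies
\[
(1-3\sqrt\varepsilon)\sum_{i\le r}s_i(Z)\le\norm{\Phi_\vB(Z)}_{S_1}+2\varepsilon\norm Z_{S_1}.
\]
\end{lemma}

\begin{proof}
Order an eigenbasis of $Z$ by decreasing absolute value of the eigenvalues, and cut it into consecutive groups of size $r$, the last of which may be smaller. Let $P_0,P_1,\dots$ be the projections onto these groups, and put $Z_j=P_jZP_j$. Let $\Pi$ project onto the support of $\Phi_\vB(P_0)$. Then $\operatorname{rank}\Pi\le dr$ and $\Tr(\Pi\Phi_\vB(P_0))=r$. For $j\ge1$, applying \eqref{eq:top-k} to the range of $P_0+P_j$ gives
\[
\Tr\big(\Pi\Phi_\vB(P_j)\big)\le2\varepsilon r .
\]
Since $|Z_j|\preceq\frac1r\norm{Z_{j-1}}_{S_1}P_j$, it follows that
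\[
\norm{\Pi\Phi_\vB(Z_j)\Pi}_{S_1}\le\Tr\big(\Pi\Phi_\vB(|Z_j|)\big)\le2\varepsilon\norm{Z_{j-1}}_{S_1}.
\]
Finally, $\Phi_\vB(Z_0)=\Pi\Phi_\vB(Z)\Pi-\sum_{j\ge1}\Pi\Phi_\vB(Z_j)\Pi$. The lemma follows from the triangle inequality and \cref{lem:rip} applied to $Z_0$.
\end{proof}

\begin{proof}[Proof of \cref{thm:recovery}]
Take $\varepsilon=1/100$. If $N<2rQ(1,\varepsilon)$, then $N^2=O(Nr)$, and we let $\Phi$ be the identity map. Otherwise, let $T$ be the largest power of $2$ with $2rT^2Q(T,\varepsilon)\le N$, and let $\Phi$ come from \cref{thm:unbalanced}. By maximality of $T$,
\[
M^2=N^2/T^2<8Nr\,Q(2T,\varepsilon),
\]
which is the claimed bound since $T\le\sqrt{N/r}$. In both cases, $\Phi$ comes from a $(2r,\varepsilon)$-lossless tuple. Quantum operators contract the trace norm, so part (1) follows from \cref{lem:rip}.

For part (2), let $Z=\widehat X-X$, so that $\norm{\Phi(Z)}_{S_1}\le2\eta$. By \cref{lem:nsp},
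\[
\sum_{i\le r}s_i(Z)\le4\eta+\tfrac14\norm Z_{S_1}.
\]
By the minimality of $\widehat X$ and Mirsky's inequality,
\[
\norm X_{S_1}\ge\norm{X+Z}_{S_1}\ge\sum_i|s_i(X)-s_i(Z)|\ge\norm X_{S_1}-2\sum_{i>r}s_i(X)+\norm Z_{S_1}-2\sum_{i\le r}s_i(Z).
\]
Combining the two displays gives $\frac12\norm Z_{S_1}\le2\sum_{i>r}s_i(X)+8\eta$, as required.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

For fixed $\varepsilon$, \cref{thm:unbalanced,thm:recovery} fall short of optimal by a quasi-polylogarithmic factor. This loss comes from the seed length and entropy loss in \cref{thm:decoupling}. Each use of \cref{lem:hashing} costs a number of random bits that depends only on the error, but we use it $O(\log^2m)$ times.

\begin{question}
Is there an explicit $(2m+O_\varepsilon(1),\varepsilon)$-decoupler with $m$ output qubits whose seed length depends only on $\varepsilon$?
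\end{question}

By the proofs in \cref{sec:lossless,sec:recovery}, a positive answer would give explicit stable recovery from $O(Nr)$ measurements for every $r$.

Our expanders are also one-sided: we make no claim that the tuple of adjoints is lossless. For graphs, two-sided expansion needed substantially new ideas \cite{HLMRZ25}.

\begin{question}
Can the tuple in \cref{thm:unitary} be chosen to be closed under taking adjoints?
\end{question}

\end{document}
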